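\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathfrak X}
\newcommand{\cE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Pointwise persistence asymptotics]{Pointwise persistence asymptotics for sums of correlated increments and for fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyu and Sivakoff found the asymptotics of the survival probability of a walk with stationary increments after integration over the starting level. We remove the integration. For an additive functional of an ergodic Markov chain that satisfies the quenched invariance principle, we prove a dichotomy: $\sqrt t$ times the survival probability either tends to zero in probability, or converges to a nonzero harmonic function for almost every starting state and every level. The second case holds under the Maxwell--Woodroofe condition, and a version in probability holds under the Dedecker--Rio condition. A finite limiting variance does not exclude the first case. For long-range correlations, we prove that the survival probability of fractional Brownian motion, in discrete and in continuous time, is asymptotic to a constant times $t^{H-1}$ for every $H\in(0,1)$.
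\end{abstract}
\maketitle

\section{Introduction}

Let $(\xi_t)_{t\in\mathbb Z}$ be a stationary sequence and $S_t=\xi_1+\dots+\xi_t$. The \emph{survival probability} from level $r$ is
\[
Q^\bullet(r,t)=\PP(r+S_1\ge0,\dots,r+S_t\ge0);
\]
see \cite{AS} for a survey. For independent centered increments of finite positive variance, the fluctuation theory initiated by Sparre Andersen shows that $\sqrt t\,Q^\bullet(r,t)$ converges \cite{Fe}.

Two kinds of results are known for correlated increments. The first kind rests on stationarity. Let $M(t)=\max_{0\le k\le t}\sum_{i=0}^{k-1}\xi_{-i}$ be the backward running maximum. Lyu and Sivakoff \cite{LS} showed that the integral of $Q^\bullet(r,t)$ over $r<0$ equals $\EE M(t)-\EE M(t-1)$. This quantity is monotone in $t$, so for $H\in(0,1)$,
\begin{equation}\label{LS}
\EE M(t)\sim Ct^{H}\quad\Longrightarrow\quad\int_{-\infty}^0Q^\bullet(r,t)\,dr\sim HC\,t^{H-1}.
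\end{equation}
For additive functionals of Markov chains with limiting variance $\gamma^2$, their main result is that the integral is asymptotic to $\gamma/\sqrt{2\pi t}$. They recover individual probabilities for upward skip-free walks and for certain finite chains. Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} used a related duality to obtain upper and lower bounds.

The second kind gives pointwise asymptotics under stronger hypotheses. Grama, Lauvergnat and Le Page \cite{GLL} assume a spectral gap and moments of order greater than two. Related results cover hyperbolic dynamical systems \cite{GQX} and walks in a time-dependent random environment \cite{HL}; see also \cite{DW2}. Here we obtain pointwise asymptotics from the hypotheses that are used for the invariance principle itself.

Let $(X_t)_{t\in\mathbb Z}$ be a stationary ergodic Markov chain on a standard Borel space $\X$, with kernel $P$ and marginal law $\mu$. Let $\xi_t=g(X_t)$ for a measurable $g:\X\to\R$. We do not assume irreducibility, so any stationary ergodic sequence is included by letting $X_t$ be its past. Put
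\[
Q^x(r,t)=\PP(r+S_1\ge0,\dots,r+S_t\ge0\mid X_0=x),\qquad q_t(x,r)=\sqrt t\,Q^x(r,t).
\]
The \emph{quenched invariance principle} holds if, for $\mu$-a.e.\ $x$, the process $(S_{\lfloor ns\rfloor}/\sqrt n)_{s\ge0}$ given $X_0=x$ converges in law to $\gamma B$. Here $B$ is standard Brownian motion and $\gamma>0$ is a constant. Write $c_\gamma=\gamma^{-1}\sqrt{2/\pi}$.

Call $V:\X\times\R\to[0,\infty)$ a \emph{profile} if, for $\mu$-a.e.\ $x$, the function $V(x,\cdot)$ is nondecreasing, right-continuous and unbounded, and
\[
V(x,r)=\EE_x[V(X_1,r+S_1);\,r+S_1\ge0]\quad(r\in\R),\qquad\int_\X\int_{-\infty}^0V(x,r)\,dr\,\mu(dx)=\frac{\gamma^2}2 .
\]

\begin{mainthm}\label{T1}
Suppose that the quenched invariance principle holds. Then exactly one of the following is true.
\begin{enumerate}
\item[(i)] For every $r\in\R$, $q_t(\cdot,r)\to0$ in $\mu$-probability.
\item[(ii)] There is a profile $V$ such that, for $\mu$-a.e.\ $x$, $\liminf_{r\to\infty}V(x,r)/r\ge1$ and
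\[
\lim_{t\to\infty}\sqrt t\,Q^x(r,t)=c_\gamma V(x,r)\qquad\text{for every }r\in\R .
\]
\end{enumerate}
\end{mainthm}

No moment or mixing assumption is made. To decide between the two cases, consider the conditions of Dedecker and Rio \cite{DR} and of Maxwell and Woodroofe \cite{MW}:
\[
\textup{(DR)}\quad g\sum_{k=1}^nP^kg\ \text{ converges in }L^1(\mu),\qquad\quad
\textup{(MW)}\quad\sum_{n\ge1}n^{-3/2}\Big\|\sum_{k=1}^nP^kg\Big\|_2<\infty .
\]

\begin{mainthm}\label{T2}
Let $g\in L^2(\mu)$ be centered and satisfy \textup{(DR)} or \textup{(MW)}, and suppose that $\gamma^2=\lim \EE S_n^2/n>0$. Then there is a profile $V$ with the following properties.
\begin{enumerate}
\item[(a)] $q_t\to c_\gamma V$ in $L^1(\X\times(-\infty,0),\mu\otimes dr)$.
\item[(b)] $q_t(\cdot,r)\to c_\gamma V(\cdot,r)$ in $\mu$-probability for every $r\in\R$, and in $L^1(\mu)$ for every $r<0$. In particular, $\sqrt t\,Q^\bullet(r,t)\to c_\gamma\int V(x,r)\,\mu(dx)$ for every $r<0$.
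\item[(c)] If \textup{(MW)} holds, or if $\sum_k\|gP^kg\|_1<\infty$, then case \textup{(ii)} of Theorem~\ref{T1} holds.
\end{enumerate}
\end{mainthm}

Integrating (a) gives the theorem of \cite{LS}. Its proof there invokes the invariance principle of \cite{DR}, whose hypothesis is (DR), so (a) and (b) need nothing further. Part (c) replaces the spectral gap and the higher moments of \cite{GLL} by a projective condition and a second moment, at the price of a null set of starting states. It covers all stationary ergodic martingale differences in $L^2$. We do not know whether almost sure convergence holds under (DR) alone.

One would like case (ii) to follow from ergodicity and $0<\gamma<\infty$, which are the hypotheses stated in \cite{LS}. This is false, even with steps $\pm1$ and the quenched invariance principle (Example~\ref{ex1}). We also show that the statement about $Q^\bullet$ fails for $r\ge0$, and that (MW) cannot be relaxed by any vanishing factor.

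The basic example of \eqref{LS} with $H\ne1/2$ is fractional Brownian motion $B^H$. Molchan \cite{Mol} proved that
\begin{equation}\label{Mol}
\PP(B^H_t\ge-1\text{ for all }t\le T)=T^{H-1+o(1)}.
\end{equation}
For $H<1/2$, M\"onch \cite{Mo} recently showed that this probability is asymptotic to a constant times $T^{H-1}$, using total positivity of the Gaussian density. For $H>1/2$, the best bounds we know of are $cT^{H-1}(\log T)^{-1/(2H)}$ from below and $CT^{H-1}$ from above \cite{AGP}. We treat the whole range and obtain an error term.

\begin{mainthm}\label{T3}
For every $H\in(0,1)$ there are $C_H,\beta\in(0,\infty)$ such that
\[
\PP(B^H_t\ge-1\text{ for all }t\le T)=C_H\,T^{H-1}\big(1+O(T^{-\beta})\big).
\]
Moreover, the walk $S_t=B^H_t$, $t\in\N$, satisfies $Q^\bullet(r,t)\sim V_H(r)\,t^{H-1}$ for every $r\in\R$. Here $V_H$ is positive and log-concave, and $\int_{-\infty}^0V_H(r)\,dr=H\,\EE\max_{[0,1]}B^H$.
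\end{mainthm}

Section~\ref{s2} proves Theorems~\ref{T1} and~\ref{T2}. We turn the duality of \cite{LS} into a mass-preserving operator that shifts the level, and apply operator ergodic theory to it. As in Denisov and Wachtel \cite{DW}, the Brownian approximation is used only once the walk is far from the boundary. Section~\ref{s3} contains the examples, and Section~\ref{s4} proves Theorem~\ref{T3}.

\section{Proof of main results}\label{s2}

Under the hypotheses of either theorem, $S_n/\sqrt n$ is asymptotically normal with variance $\gamma^2$. The invariant events $\{\sup_tM(t)=\infty\}$ and $\{\inf_tS_t=-\infty\}$ therefore have probability at least $1/2$, and hence probability one.

Let $\cE_-=\X\times(-\infty,0)$, $\cE_+=\X\times[0,\infty)$ and $m=\mu\otimes dr$. Under $\PP_{x,r}$ the chain starts at $x$, and we put $Z_t=r+S_t$ and $\tau=\inf\{t\ge1:Z_t<0\}$. The killed kernel is $KF(x,r)=\EE_{x,r}[F(X_1,Z_1);\tau>1]$, so that $Q^x(r,t)=K^t1(x,r)$. ``For a.e.\ $x$'' will mean for all $x$ in a set of full measure that the chain cannot leave. Any countable union of null sets can be avoided in this way.

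\subsection{Last exit operators}
The case $F=1$ of the first lemma is the identity of \cite{LS}.

\begin{lemma}\label{dual}
For $F\ge0$ and $t\ge1$,
\[
\int_{\cE_-}K^tF\,dm=\EE\int_{M(t-1)}^{M(t)}F(X_0,z)\,dz .\qquad\text{Hence}\qquad\sum_{t\ge1}\int_{\cE_-}K^tF\,dm=\int_{\cE_+}F\,dm .
\]
\end{lemma}
\begin{proof}
Substitute $z=r+S_t$ and shift time by $t$. The conditions $Z_0<0\le Z_1,\dots,Z_t$ become $M(t-1)\le z<\xi_0+\dots+\xi_{-t+1}$, that is, $M(t-1)\le z<M(t)$.
\end{proof}

For $f\ge0$ on $\X$, $F\ge0$ on $\cE_-$, $L,y>0$ and $c\ge0$, define functions on $\X\times\R$ by
\begin{gather*}
N_Lf(x,r)=\EE_{x,r}\sum_{0\le t<\tau}f(X_t)\1\{0\le Z_t<L\},\\
T_yF(x,r)=\EE_{x,r}\sum_{0\le t<\tau}F(X_t,Z_t-y)\1\{Z_t<y\},\qquad\bar T_cF=\int_c^{c+1}T_yF\,dy .
\end{gather*}
When $T_y$ is applied to a function on $\X\times\R$, it acts on the restriction to $\cE_-$.

\begin{lemma}\label{ops}
\begin{enumerate}
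\item[(a)] $\int_{\cE_-}N_Lf\,dm=L\mu(f)$ and $\int_{\cE_-}T_yF\,dm=\int_{\cE_-}F\,dm$.
\item[(b)] $T_{y+a}F\ge T_yT_aF$ and $N_{y+L}f\ge N_yf+T_yN_Lf$, with equality at $(x,r)$ if $r<y$.
\item[(c)] If $f$ and $F$ are integrable, then for a.e.\ $x$ the values $N_Lf(x,r)$ and $\bar T_cF(x,r)$ are finite for all $r,L,c$. If $F=F'$ $m$-a.e., then for a.e.\ $x$ and all $r$, $T_yF(x,r)=T_yF'(x,r)$ for a.e.\ $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) follows from Lemma~\ref{dual}. In the second identity, the term $t=0$ gives the integral of $F$ over $\{r<-y\}$, and the other terms give its integral over $\{-y\le r<0\}$.

For (b), group the times $t<\tau$ according to the last $l\le t$ with $Z_l<y$, and use the Markov property at $l$. Such an $l$ exists if $r<y$.

For (c), note that $K^tN_Lf\le N_Lf<\infty$ a.e.\ on $\cE_-$. By Lemma~\ref{dual}, $N_Lf<\infty$ a.e.\ on $\cE_+$ as well. The bound $N_Lf(x,r)\le N_{L+a}f(x,r+a)$ for $a>0$ extends this to all $r$. Next, $\bar T_cF\le h+N_{c+1}h$ with $h(x)=\int_{-\infty}^0F(x,s)\,ds$. The last assertion is Fubini's theorem.
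\end{proof}

Thus $T=T_1$ is a positive contraction of $L^1(\cE_-)$, and $N_nf=\sum_{k<n}T^kN_1f$ on $\cE_-$. The dichotomy is decided by the following condition.
\begin{equation}\label{FP}
T\text{ has a nonzero nonnegative fixed point in }L^1(\cE_-).
\end{equation}

\begin{lemma}\label{harm}
Assume \eqref{FP}. There is a finite $V\ge0$ with $\int_{\cE_-}V\,dm=\gamma^2/2$ and $TV=V$ a.e.\ on $\cE_-$ such that the following holds for a.e.\ $x$. The function $V(x,\cdot)$ is nondecreasing and right-continuous. For all $r$, we have $KV(x,r)=V(x,r)$ and
\begin{equation}\label{TV}
T_yV(x,r)\le V(x,r)\ \text{ for a.e. }y>0,\qquad\text{with equality for a.e. }y>r^+ .
\end{equation}
\end{lemma}
\begin{proof}
Let $W_0$ be a fixed point with integral $\gamma^2/2$, and put $W=\bar T_0W_0$ on $\cE_-$. By Lemma~\ref{ops}(b), $T_aW=\bar T_aW_0=W$ a.e.\ for each $a>0$. So for a.e.\ $x$, all $r$ and all rational $a>0$, we have $T_{y+a}W(x,r)\ge T_yW(x,r)$ for a.e.\ $y$, with equality for a.e.\ $y>r^+$. The locally integrable function $y\mapsto T_yW(x,r)$ is therefore a.e.\ constant on $(r^+,\infty)$. Call the constant $V(x,r)$. Then $V=W$ a.e.\ on $\cE_-$, and \eqref{TV} follows.

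Monotonicity follows from $T_yW(x,r)\le T_{y+a}W(x,r+a)$. Right-continuity follows by dominated convergence from $V=\bar T_cW$ with $c$ large, since $\1\{t<\tau\}$ is right-continuous in $r$. Finally, for $c\ge r^+$,
\[
V(x,r)=\int_{r-c-1}^{r-c}W(x,s)\,ds+K\bar T_cW(x,r).
\]
At each point, $\bar T_cW\le V$ with equality for large $c$. Letting $c\to\infty$ gives $V=KV$.
\end{proof}

Assume \eqref{FP} and put $N^*f=\sup_{n\in\N}N_nf/n$ on $\cE_-$. Hopf's maximal lemma \cite[Chapter 1]{Kr} says that $\int h\,dm\ge0$ over the set where some sum $\sum_{k<n}T^kh$ is positive. With $h=N_1f-\lambda V$ it gives
\begin{equation}\label{Hopf}
\int_{\cE_-\cap\{N^*f>\lambda V\}}V\,dm\le\frac{\mu(f)}\lambda .
\end{equation}
For $b\in\N$ let $f_b(x)=b\wedge\int_{-b}^0V(x,s)\,ds$, and let $f_\infty(x)=\int_{-\infty}^0V(x,s)\,ds$. Then $\mu(f_b)\uparrow\mu(f_\infty)=\gamma^2/2$.

\begin{lemma}\label{green}
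Assume \eqref{FP}, and let $0\le f^{(j)}\uparrow f_\infty$ a.e. For a.e.\ $x$ and all $r$,
\[
N_Lf_b(x,r)\le(L+b)V(x,r),\qquad\lim_{j\to\infty}\liminf_{L\to\infty}\frac{N_Lf^{(j)}(x,r)}L\ge V(x,r).
\]
\end{lemma}
\begin{proof}
By definition, $N_Lf_b\le\int_0^{L+b}T_yV\,dy$, and \eqref{TV} gives the first bound. On $\cE_-$ we also have $LV=\int_0^LT_yV\,dy\le f_\infty+N_Lf_\infty$. Hence, on $\cE_-$,
\[
\liminf_n\frac{N_nf^{(j)}}n\ge V_j:=\big(V-N^*(f_\infty-f^{(j)})\big)^+,
\]
and $V_j\uparrow V$ a.e.\ by \eqref{Hopf}. For general $r$, take $c\ge r^+$. Lemma~\ref{ops}(b) gives $N_{n+c+1}f^{(j)}\ge\bar T_cN_nf^{(j)}$. By Fatou's lemma the lower limit in question is at least $\bar T_cV_j(x,r)$, which increases to $\bar T_cV(x,r)=V(x,r)$.
\end{proof}

\subsection{Brownian approximation}
In this subsection we assume only that $(S_{\lfloor R^2s\rfloor}/R)_{s\ge0}$ converges to $\gamma B$ under $\PP_x$, for a.e.\ $x$, as $R\to\infty$ through some unbounded set of scales. All limits in $R$ are taken through that set.

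Call $A\subset\X$ \emph{good} if this convergence is uniform over $x\in A$. Under \eqref{FP} we also require, for each $b$, that $n^{-1}\sum_{t<n}f_b(X_t)\to\mu(f_b)$ in $\PP_x$-probability uniformly over $x\in A$. By the theorems of Birkhoff and Egorov there are good sets $A_1\subset A_2\subset\cdots$ with $\mu(A_j)\to1$. Put
\[
\varphi_s(z)=\PP(\gamma|B_s|\le z),\qquad G_a(z)=\frac2{\gamma^2}\int_0^a(y\wedge z)\,dy .
\]
For $z+\gamma B$ killed at $0$, these are the probability of surviving to time $s$ and the expected time spent below $a$. The function $\varphi_s$ is concave, with $\varphi_s'(0)=c_\gamma/\sqrt s$.

\begin{lemma}\label{BM}
Let $A$ be good and $a,s>0$. As $R\to\infty$, the following hold uniformly over $x\in A$.
\begin{enumerate}
\item[(a)] $\PP_{x,zR}(\tau>sR^2)\to\varphi_s(z)$, uniformly over $z\ge0$.
\item[(b)] $R^{-2}N_{aR}f(x,zR)\ge\mu(f)G_a(z)-o(1)$ for $f=1$ or $f=f_b$, uniformly over bounded $z\ge0$.
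\item[(c)] $R^{-2}N_{aR}(f_b\1_A)(x,zR)\le a(a\wedge z)+o(1)$, uniformly over $z\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take any sequences $x_i\in A$, $z_i\to z<\infty$ and $R_i\to\infty$. By the continuous mapping theorem, $\tau/R^2$ converges in law to the time $\tau_B$ at which $z+\gamma B$ hits $0$. Likewise $R^{-2}\sum_{t<\tau}f(X_t)\1\{Z_t<aR\}$ converges in law to $\mu(f)\int_0^{\tau_B}\1\{z+\gamma B_u<a\}\,du$. This gives (a), where large $z$ are handled by monotonicity. It gives (b) by Fatou's lemma.

By (a), from every point of $A\times[0,aR)$ the walk is killed within $O(R^2)$ steps with probability at least $1/2$. So the number of visits to this set before $\tau$, divided by $R^2$, has uniformly exponential tails. Since $f_b$ is bounded and $\mu(f_b)G_a(z)\le a(a\wedge z)$, this proves (c) for $z\le a$. For $z>a$, apply the strong Markov property at the first visit to $A\times[0,aR)$.
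\end{proof}

Under \eqref{FP}, Lemmas~\ref{green} and~\ref{BM}(b) show that $V(x,R)/R\ge\mu(f_b)G_a(1)/a-o(1)$ on $A$. Letting $a,b\to\infty$, we get
\begin{equation}\label{lin}
\liminf_{R\to\infty}\ \inf_{x\in A}V(x,R)/R\ge1 .
\end{equation}
In particular $V$ is a profile. For a good set $A$, write $\sigma_L=\inf\{t\ge0:X_t\in A,\ Z_t\ge L\}$.

\begin{lemma}\label{lower}
Assume \eqref{FP}. For a.e.\ $x$ and all $r$, $\liminf_RR\,\PP_{x,r}(\tau>R^2)\ge c_\gamma V(x,r)$.
\end{lemma}
\begin{proof}
Let $A=A_j$, $f=f_j\1_{A_j}$, $0<\eps<\eta$ and $\sigma=\sigma_{\eps R}$. Since $f$ vanishes off $A$,
\[
N_{\eta R}f(x,r)\le N_{\eps R}f(x,r)+\EE_{x,r}[N_{\eta R}f(X_\sigma,Z_\sigma);\sigma<\tau].
\]
By concavity, $\varphi_1(z)\ge(z\wedge\eta)\varphi_1(\eta)/\eta$. So Lemma~\ref{BM}(a,c) gives, uniformly over $x'\in A$ and $z\ge\eps$,
\[
\PP_{x',zR}(\tau>R^2)\ge(1-o(1))\,\frac{\varphi_1(\eta)}{\eta^2R^2}\,N_{\eta R}f(x',zR).
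\]
The strong Markov property at $\sigma$ yields
\[
R\,\PP_{x,r}(\tau>R^2)\ge(1-o(1))\,\frac{\varphi_1(\eta)}\eta\cdot\frac{N_{\eta R}f(x,r)-N_{\eps R}f(x,r)}{\eta R}.
\]
Let $R\to\infty$, $\eps\to0$, $\eta\to0$ and $j\to\infty$ in this order, and use both parts of Lemma~\ref{green}.
\end{proof}

\subsection{The dichotomy}
Now assume the quenched invariance principle, so that $R$ runs through all positive reals. Fix a good set $A$ with $\mu(A)>0$. Define
\[
\kappa_t=\inf\{u\ge1:X_{t+u}\in A\},\qquad k(x)=\1_A(x)\,\EE_x\kappa_0,\qquad\Theta_L=\sum_{t<\tau}\kappa_t\1\{X_t\in A,\ 0\le Z_t<L\}.
\]
By Kac's formula $\mu(k)=1$, so $\PP_x(\kappa_0>u)=O(1/u)$ for a.e.\ $x\in A$. Moreover,
\begin{equation}\label{Kac}
\tau\wedge\sigma_L\le\kappa_0+\Theta_L,\qquad\EE_{x,r}\Theta_L=N_Lk(x,r).
\end{equation}
Under \eqref{FP}, $V(X_t,Z_t)\1\{t<\tau\}$ is a nonnegative martingale. By optional stopping and \eqref{lin},
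\begin{equation}\label{reach}
\EE_{x,r}[Z_{\sigma_L};\sigma_L<\tau]\le(1+o(1))V(x,r)\qquad(L\to\infty),
\end{equation}
where the $o(1)$ does not depend on $(x,r)$.

\begin{lemma}\label{time}
Assume \eqref{FP}. For a.e.\ $x\in A$, all $r$ and all $\delta>0$,
\[
\lim_{\eps\to0}\limsup_{R\to\infty}R\,\PP_{x,r}(\tau\wedge\sigma_{\eps R}>2\delta R^2)=0 .
\]
\end{lemma}
\begin{proof}
Let $\psi_{L,u}(x,r)=\EE_{x,r}[1\wedge(\Theta_L/u)]$. By \eqref{Kac}, it suffices to prove the assertion with the probability replaced by $\psi_{\eps R,\delta R^2}(x,r)$.

We first work on $\cE_-$. Put $D=(V\,N^*k)^{1/2}$ where $V>0$, and $D=0$ elsewhere. By \eqref{Hopf},
\[
\int_{\cE_-}D\,dm\le\int_0^\infty\min(\gamma^2/2,\lambda^{-2})\,d\lambda<\infty .
\]
On the event $\{\sigma_n\ge\tau\}$ we have $\Theta_L\le\Theta_n$. So \eqref{reach} gives an integer $n_0$ such that $\psi_{L,u}\le2V/n+N_nk/u$ for all $n\ge n_0$. Take $n=n_0$ where $V=0$, and $n=\max\{n_0,\lceil(uV/N^*k)^{1/2}\rceil\}$ where $V>0$. (If $N^*k=0$, then $\psi_{L,u}=0$.) This gives
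\[
\psi_{L,u}\le4D/\sqrt u+N_{n_0}k/u .
\]
Also $\psi_{L,u}\le2L\,N^*k/u$ for $L\ge1$. Hence, on $\cE_-$ and for $\eps R\ge1$,
\[
R\,\psi_{\eps R,\delta R^2}\le D_\eps+\frac{N_{n_0}k}{\delta R},\qquad D_\eps:=\min\Big\{\frac{4D}{\sqrt\delta},\frac{2\eps N^*k}\delta\Big\}.
\]
Here $D_\eps\downarrow0$ a.e.\ as $\eps\to0$, because $N^*k<\infty$ a.e.\ on $\{V>0\}$.

For general $r$ and $y>r^+$, split $\Theta_L$ into the visits below level $y$ and the excursions above it. Since $\theta\mapsto1\wedge\theta$ is subadditive, $\psi_{L,u}\le N_yk/u+T_y\psi_{L,u}$ at $(x,r)$. Average over $y\in(c,c+1)$ with $c\ge r^+$. By Lemma~\ref{ops}(c),
\[
\limsup_RR\,\psi_{\eps R,\delta R^2}(x,r)\le\bar T_cD_\eps(x,r).
\]
The right side tends to $0$ with $\eps$ by dominated convergence, since $\bar T_cD(x,r)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The two cases clearly exclude each other. Suppose first that \eqref{FP} holds. Let $x\in A$ and $\sigma=\sigma_{\eps R}$. Then
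\[
\PP_{x,r}(\tau>R^2)\le\PP_{x,r}(\tau\wedge\sigma>2\delta R^2)+\EE_{x,r}\big[\PP_{X_\sigma,Z_\sigma}(\tau>(1-2\delta)R^2);\sigma<\tau\big].
\]
By Lemma~\ref{BM}(a), concavity and \eqref{reach}, the last term is at most $(1+o(1))c_\gamma V(x,r)/(R\sqrt{1-2\delta})$. Let $R\to\infty$, $\eps\to0$ and $\delta\to0$. By Lemma~\ref{time}, $\limsup_tq_t(x,r)\le c_\gamma V(x,r)$. The good sets exhaust $\X$ up to a null set, so Lemma~\ref{lower} and \eqref{lin} complete the proof of (ii).

Suppose now that \eqref{FP} fails. Krengel's stochastic ergodic theorem \cite[Theorem 3.4.9]{Kr} says that the Ces\`aro averages of a positive $L^1$ contraction converge locally in measure to a fixed point. Hence $N_nf/n\to0$ locally in measure on $\cE_-$ for every integrable $f\ge0$.

By Lemma~\ref{BM}(b), there is $c_0>0$ such that $N_{2^{i+2}R}1\ge c_04^iR^2$ on $A\times[2^iR,2^{i+1}R)$ for all $i\ge0$ and all large $R$. The strong Markov property bounds $\PP_{x,r}(\sigma_R<\tau)$ by $\sum_iN_{2^{i+2}R}1(x,r)/(c_04^iR^2)$. With \eqref{Kac}, we obtain
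\[
R\,\PP_{x,r}(\tau>R^2)\le R\,\PP_x(\kappa_0>R^2/2)+\frac{2N_Rk}R+\frac4{c_0}\sum_{i\ge0}2^{-i}\,\frac{N_{2^{i+2}R}1}{2^{i+2}R}.
\]
Each quotient $N_L1/L$ has integral $1$ over $\cE_-$. So $q_t\to0$ locally in measure on $\cE_-$. Since $K^lq_t\le q_{t+l}$ for all $l$, Lemma~\ref{dual} gives the same on $\cE_+$. Monotonicity in $r$ now yields (i).
\end{proof}

\subsection{Projective conditions}
We use the following known facts. Under (DR) \cite{DR,DM} or (MW) \cite{PU,CM}, the limit $\gamma^2$ exists and $\EE\max_{k\le n}S_k^2=O(n)$. Also, for every bounded continuous functional of the Donsker process, the conditional expectation given $X_0$ converges in $L^1(\mu)$ to its value for $\gamma B$. The quenched invariance principle holds under (MW) \cite[Theorem 2.7]{CM}, and under $\sum_k\|gP^kg\|_1<\infty$ \cite[Theorem 2.1]{DMP}.

Since $M(n)$ has the law of $S_n-\min_{0\le k\le n}S_k$, it follows that
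\begin{equation}\label{Mn}
\EE M(n)\sim\gamma\sqrt{2n/\pi},\qquad\EE M(n)^2\asymp n .
\end{equation}
As in \cite{MW}, we work with the resolvent of $P$.

\begin{prop}\label{fixed}
The hypotheses of Theorem~\ref{T2} imply \eqref{FP}.
\end{prop}
\begin{proof}
For $0\le s<1$, put $h_s=\sum_{t\ge1}s^tP^tg$, and define on $\cE_-$
\[
v_s(x,r)=(1-s)\sum_{t\ge1}s^t\,\EE_{x,r}[Z_t;t<\tau].
\]
It suffices to show that $v_s$ converges in $L^1(\cE_-)$ along some sequence $s\uparrow1$. Indeed, let $W$ be the limit. By Lemma~\ref{dual}, $\int v_s\,dm=\frac12(1-s)^2\sum_ts^t\,\EE M(t)^2$, so $W\ne0$ by \eqref{Mn}. Decomposing at the last visit below level $1$ gives
\[
v_s(x,r)\ge\EE_{x,r}\sum_{l<\tau}s^l\,v_s(X_l,Z_l-1)\1\{Z_l<1\}.
\]
By Fatou's lemma $W\ge TW$, and equality holds because the two sides have the same integral.

The function $v_s$ is the expected position of the killed walk at an independent geometric time, and $h_s(x)$ is the expected increment of the free walk up to such a time. Lack of memory gives
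\begin{equation}\label{vs}
v_s/s=\EE_{x,r}[Z_1-s^{\tau-1}Z_\tau;\tau\ge2]+u_s,\qquad u_s:=\EE_{x,r}[h_s(X_1)-s^{\tau-1}h_s(X_\tau);\tau\ge2].
\end{equation}
Start from the measure $m|_{\cE_-}$ and restrict to $\{\tau\ge2\}$. By Lemma~\ref{dual}, $(X_1,Z_1)$ is then distributed as $m$ on $\{0\le z<g(x)\}$, and $(X_\tau,Z_\tau)$ as $m$ on $\{g(x)\le z<0\}$. Since $g\in L^2$, the first term in \eqref{vs} converges in $L^1(\cE_-)$. Under (DR), $h_s$ converges in $L^1(|g|\mu)$ by Abel summation. So $u_s$ converges too, and this case is finished.

Assume (MW). Let $s_j=1-2^{-j}$, $d_j=h_{s_{j+1}}-h_{s_j}$ and
\[
e_j=2^{-j/2}\big(\|g\|_2+\|h_{s_j}\|_2+\|h_{s_{j+1}}\|_2\big).
\]
We have $h_s=(1-s)\sum_ns^n\sum_{k=1}^nP^kg$ and $\sum_j2^{-3j/2}s_j^n\le Cn^{-3/2}$, so $\sum_je_j<\infty$. From $h_s=sP(g+h_s)$ we get
\[
a_j:=(1-s_{j+1}P)d_j=2^{-j-1}P(g+h_{s_j}).
\]
Consequently $\|d_j\|_2\le2^{j/2}e_j$, $\|a_j\|_2\le2^{-j/2}e_j$ and $\|(1-P)d_j\|_2\le2^{1-j/2}e_j$. By Dynkin's formula,
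\[
u_{s_{j+1}}-u_{s_j}=\EE_{x,r}\sum_{t=1}^{\tau-1}s_{j+1}^{t-1}a_j(X_t)-\EE_{x,r}\big[(s_{j+1}^{\tau-1}-s_j^{\tau-1})h_{s_j}(X_\tau);\tau\ge2\big].
\]
By Lemma~\ref{dual} and summation by parts, the $L^1(\cE_-)$ norm of the first term is at most
\[
(1-s_{j+1})\sum_{t\ge1}s_{j+1}^{t-1}\,\EE[M(t)|a_j(X_0)|]\le C2^{j/2}\|a_j\|_2\le Ce_j .
\]
In the second term, write $h_{s_j}=\sum_{i<j}d_i$ and sum over $j>i$. The norms of these terms add up to at most $\sum_iJ_i$, where, with $n=2^i$,
\[
J_i=\int_{\cE_-}\EE_{x,r}\big[|d_i(X_\tau)|\,(1\wedge\tfrac{\tau-1}n)\big]\,dm .
\]

To bound $J_i$, extend the stationary walk $S$ to negative times. If $S_{t-1}\ge y>S_t$, let $\ell(t,y)$ be the length of the maximal run of times ending at $t-1$ on which $S\ge y$. Otherwise let $\ell(t,y)=0$. The substitution used in Lemma~\ref{dual}, followed by averaging over $n$ time shifts, gives
\[
J_i=\frac1n\,\EE\int_\R\sum_{t=1}^n|d_i(X_t)|\,\Big(1\wedge\frac{\ell(t,y)}n\Big)\,dy .
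\]
For fixed $y$ the runs are disjoint, and all but the first lie in $[1,n]$. So $\sum_{t=1}^n1\wedge(\ell(t,y)/n)\le2$. This sum vanishes unless $|y|\le\max_{t\le n}|S_t|$. By Cauchy--Schwarz, $J_i\le Cn^{-1/2}\|\max_{t\le n}|d_i(X_t)|\|_2$. Finally,
\[
|d_i(X_t)|\le\EE\Big[|d_i(X_n)|+\sum_{l=0}^{n-1}|(1-P)d_i|(X_l)\,\Big|\,X_0,\dots,X_t\Big].
\]
Doob's inequality bounds the norm of the maximum by $2\|d_i\|_2+2n\|(1-P)d_i\|_2\le6\sqrt n\,e_i$. Thus $J_i\le Ce_i$, and $u_{s_j}$ converges in $L^1(\cE_-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $V$ be given by Proposition~\ref{fixed} and Lemma~\ref{harm}. Part (c) follows from the proof of Theorem~\ref{T1}.

For the other parts, note that every sequence of scales has a subsequence along which the invariance principle holds under $\PP_x$ for a.e.\ $x$. So $V$ is a profile by \eqref{lin}. By Lemma~\ref{lower}, $(c_\gamma V-q_t)^+(\cdot,r)\to0$ in $\mu$-probability for every $r$. For each $l\ge0$, \eqref{LS} and \eqref{Mn} give
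\[
\int_{\cE_-}K^lq_t\,dm=\sqrt{\frac t{t+l}}\int_{\cE_-}q_{t+l}\,dm\longrightarrow\frac\gamma{\sqrt{2\pi}}=\int_{\cE_-}K^l(c_\gamma V)\,dm .
\]
By Scheff\'e's argument, $q_t\to c_\gamma V$ in $L^1$ of the measure $m|_{\cE_-}K^l$. The case $l=0$ is (a).

By Lemma~\ref{dual}, $q_t\to c_\gamma V$ locally in measure on all of $\X\times\R$. Since $q_t$ is nondecreasing in $r$ and $V$ is right-continuous, $(q_t-c_\gamma V)^+(\cdot,r)\to0$ in probability for every $r$. For $r<0$, uniform integrability follows from (a) and the bound $q_t(x,r)\le|r|^{-1}\int_r^0q_t(x,s)\,ds$. This proves (b).
\end{proof}

\section{Computation and examples}\label{s3}

In both examples the increments are obtained by concatenating i.i.d.\ finite words of finite mean length $\bar L$. The state $X_t$ records the current word and the position in it, and $g$ is the current letter. This is an irreducible, aperiodic, positive recurrent chain on a countable set.

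\begin{example}[Finite limiting variance is not enough]\label{ex1}
The words $(+1)$ and $(-1)$ each have probability $1/4$. For $h\ge1$, the \emph{spikes} $(+1)^h(-1)^h$ and $(-1)^h(+1)^h$ each have probability $p_h=c\,h^{-3}/\log(h+1)$, where $\sum_hp_h=1/4$.

The signs of distinct words are independent and symmetric. Hence, for the letters $w_i$ of a single word,
\[
\sum_{|n|\le N}\operatorname{Cov}(\xi_0,\xi_n)=\bar L^{-1}\,\EE\sum_{|i-j|\le N}w_iw_j .
\]
A spike contributes $0$ to the double sum if $2h\le N$, and $O(hN)$ otherwise. Since $N\sum_{h>N/2}hp_h\to0$, the covariance series converges to $\gamma^2=1/(2\bar L)$.

At the ends of words the walk is a lazy simple random walk. The tallest spike among $n$ words has height $o(\sqrt n)$ in probability. So the invariance principle holds from every state.

Suppose that case (ii) of Theorem~\ref{T1} held, and let $o$ be a state at the end of a word. Let $x$ lie in $(-1)^h(+1)^h$ with $l$ letters left, where $1\le l\le h$. For $-1\le r<0$ and large $l$, we would have $V(x,r)=V(o,r+l)\ge l/2$. Since $\mu(x)=p_h/\bar L$ and $\sum_hh^2p_h=\infty$, this contradicts $\int_{\cE_-}V\,dm<\infty$. So (i) holds. Every state has positive mass, and therefore
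\[
Q^x(r,t)=o(t^{-1/2})\qquad\text{for all }x\text{ and }r .
\]
\end{example}

\begin{example}[Averaging at nonnegative levels]\label{ex2}
Let $(+1)$ and $(-1)$ each have probability $1/4$, and let the word of $h$ zeros have probability proportional to $h^{-9/4}$. Then $Pg=0$, so all of Theorem~\ref{T2} applies. However, the stationary chain starts with at least $t$ zeros ahead of it with probability of order $t^{-1/4}$. Thus $Q^\bullet(r,t)\ge ct^{-1/4}$ for every $r\ge0$.
\end{example}

\begin{remark}[Optimality of (MW)]
Given any nonnegative $a_n\to0$, Peligrad and Utev \cite{PU} construct a stationary ergodic chain and a centered $g\in L^2$ such that $\sum_na_nn^{-3/2}\|\sum_{k\le n}P^kg\|_2<\infty$, while $S_n/\sqrt n$ is not tight. Then $\EE M(n)\ge\frac12\EE|S_n|$ is not $O(\sqrt n)$. By Lemma~\ref{dual}, $q_t$ is unbounded in $L^1(\cE_-)$, so the conclusion of Theorem~\ref{T2}(a) fails.
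\end{remark}

\section{Application: fractional Brownian motion}\label{s4}

For $S=B^H$, the relation \eqref{LS} gives the integrated survival probability. To remove the integration we show that, under the conditioning, the starting level and the time horizon are almost independent. Constants in this section may depend on $H$.

The process $Y(s)=e^{-Hs}B^H(e^s)$ is stationary, with covariance
\[
\rho(s)=\tfrac12e^{-H|s|}+\tfrac12e^{H|s|}\big(1-(1-e^{-|s|})^{2H}\big).
\]
The Laplace transform of $\rho$ on $(0,\infty)$ is $\frac12[(p+H)^{-1}+(p-H)^{-1}-\mathrm B(p-H,2H+1)]$, where $\mathrm B$ is the beta function. Continue it analytically, add the values at $p=\pm i\lambda$, and use the reflection formula. This gives the known expression
\[
\hat\rho(\lambda)=\pi^{-1}\Gamma(2H+1)\sin(\pi H)\cosh(\pi\lambda)\,\Gamma(-H+i\lambda)\,\Gamma(-H-i\lambda),
\]
which is analytic for $|\operatorname{Im}\lambda|<H\wedge(1-H)$. By Stirling's formula, $|\hat\rho(\lambda)|\asymp(1+|\lambda|)^{-1-2H}$ in a narrower strip. By Cauchy's estimate we can fix $\alpha\in(0,H)$ such that
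\begin{equation}\label{strip}
|\hat\rho(\lambda\pm i\alpha)-\hat\rho(\lambda)|\le\hat\rho(\lambda)/3\qquad(\lambda\in\R).
\end{equation}

For a compact $I\subset\R$ and a continuous function $b$, let $F_I(b)=\log\PP(Y\ge b\text{ on }I)$. Write $\|u\|^2=\int_\R(u^2+(u'')^2)$. The next lemma is a decay of correlations estimate for a log-concave measure, in the spirit of Helffer and Sj\"ostrand \cite{HS}. Its proof combines the coupling of Langevin dynamics, as in \cite{FS}, with the exponential weights of Combes and Thomas \cite{CT}. It uses no sign condition on the correlations.

\begin{lemma}\label{decay}
There is a constant $C$, independent of $I$ and $b$, such that for all smooth $u,v$,
\begin{gather}
\big|\sqrt{-F_I(b+u)}-\sqrt{-F_I(b)}\big|\le C\|u\|,\label{lip}\\
|F_I(b+u+v)-F_I(b+u)-F_I(b+v)+F_I(b)|\le C\,\|e^{\alpha s}u\|\,\|e^{-\alpha s}v\| .\label{mixed}
\end{gather}
\end{lemma}
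\begin{proof}
By approximation we may take $I$ finite and replace $F_I$ by
\[
F(b)=\log\EE\exp\Big(-\sum_{s\in I}U(Y(s)-b(s))\Big),\qquad U(y)=k(y\wedge0)^2,
\]
provided that the bounds do not depend on $k$. Let $\Sigma$ be the covariance matrix of $Y$ on $I$, and put $|u|_*^2=\langle u,\Sigma^{-1}u\rangle$. By Cauchy--Schwarz, $|u|_*^2\le\frac1{2\pi}\int|\hat u|^2/\hat\rho\le C\|u\|^2$.

Let $\nu_b$ be the law of $Y|_I$ tilted by the weight in the definition of $F(b)$, and let $\mathfrak m(b)$ be its mean. Translating the variable of integration gives
\[
\partial_uF(b)=-\langle u,\Sigma^{-1}\mathfrak m(b)\rangle .
\]
The weight is at most $1$, so Jensen's inequality gives $\langle\zeta,\mathfrak m(b)\rangle\le-F(b)+\frac12\langle\zeta,\Sigma\zeta\rangle$ for all $\zeta$. With $\zeta=\Sigma^{-1}\mathfrak m(b)$ we get $|\mathfrak m(b)|_*^2\le-2F(b)$, and \eqref{lip} follows.

Let $\omega=\operatorname{diag}(e^{\alpha s})$ and $\mathsf A=\omega^{-1}\Sigma^{-1}\omega$. The matrix $\mathsf A^{-1}$ has entries $e^{-\alpha(s-s')}\rho(s-s')$. By \eqref{strip} and the Fourier representation, $\Sigma^{-1/2}\mathsf A^{-1}\Sigma^{-1/2}$ is within $1/3$ of the identity in operator norm. Its inverse is therefore within $1/2$ of the identity, and so
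\begin{equation}\label{coer}
\langle w,\mathsf Aw\rangle\ge\tfrac12|w|_*^2,\qquad|\langle w',\mathsf Aw\rangle|\le\tfrac32|w'|_*|w|_* .
\end{equation}

The law $\nu_b$ is stationary for the diffusion with drift $-\Sigma^{-1}y-U'(y-b)$ and noise $\sqrt2$ times a standard Brownian motion. Run the diffusions for $b$ and $b+v$ from their stationary laws, with the same noise. Since $U'$ is nondecreasing, their difference $w$ satisfies $\dot w=-\Sigma^{-1}w-\mathsf D(w-v)$, where $\mathsf D$ is random, diagonal and nonnegative. Put $\tilde w=\omega^{-1}w$ and $\tilde v=\omega^{-1}v$. As $\mathsf D$ commutes with $\omega$, \eqref{coer} gives, in the Euclidean norm,
\[
\tfrac12\tfrac d{dt}|\tilde w-\tilde v|^2\le-\langle\tilde w-\tilde v,\mathsf A\tilde w\rangle\le-\tfrac14|\tilde w|_*^2+\tfrac94|\tilde v|_*^2 .
\]
At all times $\EE w=\mathfrak m(b+v)-\mathfrak m(b)$. Taking expectations, averaging over a long time and using Jensen's inequality, we get $|\omega^{-1}\EE w|_*\le3|\tilde v|_*$. Hence
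\[
|\partial_uF(b+v)-\partial_uF(b)|=|\langle\omega u,\mathsf A\,\omega^{-1}\EE w\rangle|\le\tfrac92|\omega u|_*|\omega^{-1}v|_* .
\]
Integrating along the segment from $b$ to $b+u$ proves \eqref{mixed}.
\end{proof}

Let $\mathcal I=\R$ in continuous time and $\mathcal I=\{\log n:n\in\N\}$ in discrete time. Put $b_r(s)=-re^{-Hs}$ and
\[
p(r,\ell)=\PP\big(Y\ge b_r\text{ on }\mathcal I\cap(-\infty,\ell]\big).
\]
This is the survival probability from level $r$ up to time $e^\ell$. Below, $r$ and $r'$ range over a fixed compact subset of $(0,\infty)$ in continuous time, and of $\R$ in discrete time.

\begin{prop}\label{ratio}
There is $\beta>0$ such that $\log p(r',\ell)-\log p(r,\ell)$ converges to a finite limit as $\ell\to\infty$ in $\mathcal I$, with error $O(e^{-\beta\ell})$ uniformly in $r,r'$.
\end{prop}
\begin{proof}
First, $p(r,\ell)\ge e^{-C\ell}$ for $\ell\ge1$. In continuous time this follows from \eqref{Mol} and scaling. In discrete time it follows for $r=1$ by inclusion, and for other $r$ from \eqref{lip}. Events of probability $O(e^{-c\ell^2})$ are therefore negligible in what follows.

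It suffices to show that the difference of logarithms changes by $O(e^{-\beta\ell})$ when $\ell$ is replaced by $\ell'\in\mathcal I\cap[\ell,\ell+1]$. Let $L=H^{-1}\log\ell$. In continuous time, the constraint on $(-\infty,-L]$ fails with probability $\PP(\min_{[0,1]}B^H<-r\ell)=O(e^{-c\ell^2})$. In discrete time that constraint is empty. So we may use the index sets $I=\mathcal I\cap[-L,\ell]$ and $I'=\mathcal I\cap[-L,\ell']$.

Since $\alpha<H$, the function $b_{r'}-b_r$ agrees on $[-L,\infty)$ with a smooth $u$ such that $\|e^{\alpha s}u\|\le C\ell$. Let $\delta=e^{-\alpha\ell/4}$. Choose a smooth $v\le0$, supported in $[\ell,\ell+2]$ and equal to $-\ell$ on $[\ell+\delta,\ell+1]$, with $\|e^{-\alpha s}v\|\le C\ell\,\delta^{-2}e^{-\alpha\ell}$. By \eqref{mixed},
\[
F_{I'}(b_{r'})-F_{I'}(b_r)=F_{I'}(b_{r'}+v)-F_{I'}(b_r+v)+O(\ell^2e^{-\alpha\ell/2}).
\]
It remains to prove, for $r$ and likewise for $r'$, that
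\begin{equation}\label{soft}
0\le F_I(b_r)-F_{I'}(b_r+v)\le Ce^{-\beta\ell}.
\end{equation}

The left inequality holds because $v=0$ on $I$. For the right one, let $u_1(s)=2\ell\delta^H\phi(s-\ell)$, where $\phi\ge0$ is a fixed smooth bump with $\phi(0)=1$. We have $\EE(Y(s)-Y(s'))^2\le C|s-s'|^{2H}$. By the Gaussian supremum inequality, outside an event of probability $O(e^{-c\ell^2})$,
\[
\sup_{s\in[\ell,\ell+\delta]}|Y(s)-Y(\ell)|\le\ell\delta^H\qquad\text{and}\qquad\inf_{[\ell,\ell+1]}Y\ge-\ell/2 .
\]
For large $\ell$, if these bounds hold and $Y\ge b_r+u_1$ on $I$, then $Y\ge b_r+v$ on $I'$. Thus
\[
e^{F_{I'}(b_r+v)}\ge e^{F_I(b_r+u_1)}-O(e^{-c\ell^2}).
\]
By \eqref{lip}, $F_I(b_r+u_1)\ge F_I(b_r)-C\ell^{3/2}\delta^H$. This proves \eqref{soft} for any $\beta<\alpha H/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
In continuous time, put $G(\ell)=\log p(1,\ell)$. By self-similarity, $p(e^{-Ha},\ell)=p(1,\ell+a)$. So Proposition~\ref{ratio} gives
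\[
G(\ell+a)-G(\ell)=\theta(a)+O(e^{-\beta\ell}),\qquad\text{uniformly in }a\in[0,1].
\]
The function $\theta$ is additive and monotone, hence linear. By \eqref{Mol}, $\theta(a)=(H-1)a$. Summing the errors shows that $G(\ell)+(1-H)\ell$ converges to a finite limit with error $O(e^{-\beta\ell})$. This is the first assertion.

In discrete time, Proposition~\ref{ratio} gives $Q^\bullet(r,t)/Q^\bullet(0,t)\to\psi(r)\in(0,\infty)$ for every $r$. These ratios are nondecreasing in $r$, and they are log-concave by Pr\'ekopa's theorem. So $\psi$ has both properties. By \eqref{LS},
\begin{equation}\label{last}
Q^\bullet(0,t)\int_{-\infty}^0\frac{Q^\bullet(r,t)}{Q^\bullet(0,t)}\,dr\sim H\,\EE\big[\max\nolimits_{[0,1]}B^H\big]\,t^{H-1}.
\end{equation}

Suppose that $\psi=1$ on $(-\infty,0]$. Then $\psi\equiv1$, by monotonicity and log-concavity. Fatou's lemma in \eqref{last} gives $Q^\bullet(1,t)\sim Q^\bullet(0,t)=o(t^{H-1})$. This contradicts the first assertion, since $Q^\bullet(1,t)$ is at least the continuous-time probability.

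Hence $\psi(r_0)<1$ for some $r_0<0$. By log-concavity, the ratios are at most $e^{-c|r|}$ for $r\le r_0$ and all large $t$. Dominated convergence in \eqref{last} completes the proof, with $V_H$ the appropriate multiple of $\psi$.
\end{proof}

\end{document}
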